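\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\title{The Ramsey number of the loose four-cycle versus cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
Kostochka, Mubayi and Verstra\"ete conjectured that the Ramsey number of a loose cycle versus a clique satisfies $R(C_l^r,K_n^r)=n^{l/(l-1)+o(1)}$ for all fixed $r,l\geq 3$. For $l=4$ the best lower bound had exponent $5/4$, and the conjectured lower bound was available only by assuming the first open case of the girth conjecture of Erd\H{o}s. We prove this lower bound unconditionally, and conclude that $R(C_4^r,K_n^r)=n^{4/3+o(1)}$ for every fixed $r\geq 3$.

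The construction starts from a point-line geometry whose only short cycles are parallelograms, and destroys these using counterexamples to the Alon--Saks--Seymour conjecture. It also gives 3-uniform hypergraphs of girth at least five with $n^{16/13-o(1)}$ vertices and no independent set of size $n$, an exponent which Nie and Verstra\"ete had obtained under the same assumption.
\end{abstract}

\section{Introduction}

Sets $e_1,\ldots,e_l$ form a \emph{loose cycle} of length $l$, written $C_l$, if cyclically consecutive sets have exactly one common element, these $l$ elements are distinct, and all other pairs of the sets are disjoint. We write $C_l^r$ when every set has size $r$, and $K_n^r$ for the complete $r$-uniform hypergraph ($r$-graph) on $n$ vertices. The Ramsey number $R(C_l^r,K_n^r)$ is the least $N$ such that every $r$-graph on $N$ vertices contains a $C_l^r$ or an independent set of size $n$.

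For graphs, the case $l=4$ is a notorious problem. Bohman and Keevash \cite{BK} showed that $R(C_4^2,K_n^2)=\Omega(n^{3/2}/\log n)$, the bound $O((n/\log n)^2)$ can be found in Caro, Li, Rousseau and Zhang \cite{CLRZ}, and the correct exponent is unknown. In this paper we find the exponent in every other uniformity.

The problem for $r\geq 3$ goes back to Kostochka, Mubayi and Verstra\"ete, whose results include the following.

\begin{theorem}[Kostochka, Mubayi and Verstra\"ete \cite{KMV}]
\label{kmv}
For every fixed $r\geq 3$ we have $R(C_3^r,K_n^r)=n^{3/2+o(1)}$ and $R(C_5^r,K_n^r)=\Omega((n/\log n)^{5/4})$.
\end{theorem}

They proposed a general conjecture, which we state as in \cite{NV}.

\begin{conjecture}[Kostochka, Mubayi and Verstra\"ete \cite{KMV}]
\label{conj}
For all fixed $r,l\geq 3$,
$$R(C_l^r,K_n^r)=n^{l/(l-1)+o(1)}.$$
\end{conjecture}

Most of the later work concerns upper bounds. Collier-Cartaino, Graber and Jiang \cite{CGJ} proved that $R(C_l^r,K_n^r)=O(n^{1+1/(\lfloor l/2\rfloor-1)})$ for $l\geq 4$, and M\'eroueh \cite{Mer} proved that $R(C_l^3,K_n^3)=O(n^{1+1/\lfloor (l+1)/2\rfloor})$. Nie and Verstra\"ete \cite{NV} report the bound $R(C_4^3,K_n^3)\leq n^{4/3+o(1)}$. Very recently Basu, Dhawan and Methuku \cite{BDM} showed that $R(C_3^r,K_n^r)=o(n^{3/2})$.

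The lower bounds in Theorem \ref{kmv} come from generalized quadrangles and hexagons. To state what the method gives in general, we need a definition. A \emph{Berge cycle} of length $l\geq 2$ consists of distinct vertices $x_1,\ldots,x_l$ and distinct edges $e_1,\ldots,e_l$ with $x_i,x_{i+1}\in e_i$, indices being taken modulo $l$. It is \emph{non-trivial} if no vertex lies in all of its edges. Loose cycles are non-trivial Berge cycles.

\begin{theorem}[Nie and Verstra\"ete \cite{NV}]
\label{conditional}
Fix $r,l\geq 3$. Suppose that for all large $N$ there is a graph with $N$ vertices, $\Omega(N^{1+1/l})$ edges and girth more than $2l$. Then there are $r$-graphs on $\Omega((n/\log n)^{l/(l-1)})$ vertices with no non-trivial Berge cycle of length $l$ and no independent set of size $n$.
\end{theorem}

The hypothesis is the girth conjecture of Erd\H{o}s, which for $l\geq 3$ is known only when $l=3$ or $l=5$. For $l=4$ it asks for $\Omega(N^{5/4})$ edges, whereas the exponent $6/5$ given by generalized hexagons \cite{Ben} has stood since 1966. Accordingly, the best lower bound on $R(C_4^r,K_n^r)$ has been $\Omega((n/\log n)^{5/4})$ (see \cite{NV}).

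Our main result establishes Conjecture \ref{conj} for $l=4$.

\begin{theorem}
\label{main}
For every fixed $r\geq 3$ there is a constant $c_r$ such that
$$n^{4/3}\exp\left(-(\log n)^{1/2+o(1)}\right)\leq R(C_4^r,K_n^r)\leq c_rn^{4/3}.$$
The lower bound is attained by $r$-graphs with no non-trivial Berge cycle of length at most four.
\end{theorem}

The substance of Theorem \ref{main} is the lower bound. To our knowledge, four is the first even length for which the conjectured lower bound has been reached, and the first length for which it has been reached while the corresponding case of the girth conjecture is open. We include a short proof of the upper bound so that the exponent is determined here for all $r$.

The construction rests on the following observation. We work with the points of $\F_q^4$ and the lines whose directions lie on a moment curve, as in Wenger's graphs \cite{Wen}. This geometry has the size required by Theorem \ref{conditional}, and its only polygons with at most four sides are parallelograms. These are far too numerous to be removed by deleting a few incidences. But in a hypergraph we are free to decide which \emph{pairs} of points of a line may lie in a common edge. We use this freedom to destroy every parallelogram, while every large set still contains many permitted $r$-tuples. The rule for permitting pairs comes from a graph which has no large independent set and yet is an edge-disjoint union of very few complete bipartite graphs. Such graphs exist by results in communication complexity \cite{Goos,BBGJK}. We then finish by inserting random stars, following \cite{KMV,NV}.

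Our second result concerns hypergraphs of \emph{girth at least five}, meaning that they have no Berge cycle of length 2, 3 or 4, trivial or not.

\begin{theorem}
\label{girthfive}
There are 3-graphs of girth at least five with $n^{16/13-o(1)}$ vertices and no independent set of size $n$.
\end{theorem}

Random hypergraphs give the exponent $6/5$ here. Nie and Verstra\"ete \cite{NV} obtained $16/13$ assuming the girth conjecture for $l=4$.

\section{Notation and Tools}

We write $[k]$ for $\{1,\ldots,k\}$, and logarithms are natural. The integer $r\geq 3$ is fixed throughout, and all asymptotic notation may depend on it. A set of vertices of a hypergraph $H$ is \emph{independent} if it contains no edge, and $\alpha(H)$ is the largest size of such a set.

A \emph{biclique} $(P,Q)$ is the complete bipartite graph between two disjoint sets $P$ and $Q$, its \emph{sides}, which we allow to be empty. A \emph{biclique partition} of a graph is a list of edge-disjoint bicliques whose edges together are exactly the edges of the graph. Alon, Saks and Seymour conjectured that a graph with a partition into $k$ bicliques is $(k+1)$-colourable. This was disproved by Huang and Sudakov \cite{HS}, and G\"o\"os \cite{Goos} showed that no polynomial in $k$ is an upper bound. We use the following stronger result; see also \cite{AHHM} for this formulation.

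\begin{proposition}[Balodis, Ben-David, G\"o\"os, Jain and Kothari \cite{BBGJK}]
\label{ass}
For every $k$ there is a finite graph which has a partition into $k$ bicliques and whose chromatic number is at least $\exp((\log k)^{2-o(1)})$ as $k\to\infty$.
\end{proposition}

This is the only external result needed for Theorem \ref{main}. For Theorem \ref{girthfive} we need one more.

\begin{proposition}[Lazebnik and Verstra\"ete \cite{LV}]
\label{lv}
The maximum number of edges in a 3-graph of girth at least five on $s$ vertices is $(1/6+o(1))s^{3/2}$.
\end{proposition}

\section{Splitters}

In this section we construct the set system which will destroy the parallelograms.

\begin{definition}
\label{splitter}
A \emph{splitter of order $h$} on a finite set $V$ is a family of subsets $T_{\sigma,j}$ of $V$, where $\sigma\in[h]$ and $j\in[r]$, with the following properties.
\begin{enumerate}[label=\textup{(S\arabic*)}]
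\item\label{disjoint} For each $\sigma$, the sets $T_{\sigma,1},\ldots,T_{\sigma,r}$ are pairwise disjoint.
\item\label{split} For every $U\subseteq V$ with $|U|\geq h$ there is a $\sigma$ such that $|U\cap T_{\sigma,j}|\geq |U|/h$ for all $j\in[r]$.
\item\label{nocross} There are no $x_1,x_2,x_3,x_4\in V$, indices $\sigma,\sigma'$ (possibly equal), and indices $i\neq j$ and $i'\neq j'$ such that
$$x_1,x_4\in T_{\sigma,i},\quad x_2,x_3\in T_{\sigma,j},\quad x_1,x_2\in T_{\sigma',i'},\quad x_3,x_4\in T_{\sigma',j'}.$$
\end{enumerate}
\end{definition}

We need a splitter whose order is smaller than any fixed power of $|V|$. The first step is to pass from chromatic number to independence number in Proposition \ref{ass}.

\begin{lemma}
\label{smallindependence}
Let $V$ be a set of size $N$. For some $k\leq\exp((\log N)^{1/2+o(1)})$ there is a graph $G$ on $V$ which has a partition into $k$ bicliques and satisfies $\alpha(G)<k$.
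\end{lemma}

\begin{proof}
By Proposition \ref{ass}, for some $k$ with $4\leq k\leq\exp((\log N)^{1/2+o(1)})$ there is a graph $G_0$ with a partition into $k$ bicliques and chromatic number more than $2kN$. Two vertices which belong to exactly the same sides of these bicliques are non-adjacent and have the same neighbours, so deleting one of them does not change the chromatic number. We may therefore assume that $G_0$ has at most $3^k$ vertices.

Some non-empty induced subgraph $G_1$ of $G_0$ satisfies $\alpha(G_1)<|V(G_1)|/N$. Otherwise we could remove a largest independent set $2kN$ times and be left with at most $3^k(1-1/N)^{2kN}\leq 3^ke^{-2k}<1$ vertices, which would colour $G_0$ with $2kN$ colours.

Delete from $G_1$ one side of each biclique. There are $2^k$ ways of doing so, each leaves an independent set, and every independent set of $G_1$ is contained in one of the sets which arise. Let $\tau:V\to V(G_1)$ be a uniformly random map. The probability that $\tau$ sends at least $k$ elements into one of these sets is at most
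$$2^k\binom{N}{k}N^{-k}\leq\frac{2^k}{k!}<1.$$
Fix a map $\tau$ for which this does not happen, and join $x,y\in V$ in $G$ if $\tau(x)$ and $\tau(y)$ are adjacent. Then $\alpha(G)<k$, and the preimages of the $k$ bicliques form a biclique partition of $G$.
\end{proof}

The argument for \ref{nocross} in the next lemma is the one used by Alon, Hanneke, Holzman and Moran \cite{AHHM} to obtain partial concept classes of VC-dimension one from biclique partitions.

\begin{lemma}
\label{splitterexists}
Every set $V$ of size $N$ has a splitter of order at most $\exp((\log N)^{1/2+o(1)})$.
\end{lemma}

\begin{proof}
Let $G$ be given by Lemma \ref{smallindependence}, with bicliques $(P_1,Q_1),\ldots,(P_k,Q_k)$. For every $U\subseteq V$ with $|U|\geq 2k$ there is an $a\in[k]$ such that
\begin{equation}
\label{onesplit}
\min\{|U\cap P_a|,|U\cap Q_a|\}\geq |U|/(2k).
\end{equation}
Indeed, if not, then deleting the smaller of $U\cap P_a$ and $U\cap Q_a$ for each $a$ would leave an independent subset of $U$ of size more than $|U|/2\geq k$.

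For $\sigma=(a_1,\ldots,a_{r-1})\in[k]^{r-1}$ define
$$T_{\sigma,j}=Q_{a_1}\cap\cdots\cap Q_{a_{j-1}}\cap P_{a_j}\quad (j\in[r-1]),\qquad T_{\sigma,r}=Q_{a_1}\cap\cdots\cap Q_{a_{r-1}}.$$
Put $h=(2k)^{r-1}$, and add indices $\sigma$ all of whose sets are empty until there are $h$ indices. If $i<j$ then $T_{\sigma,i}\subseteq P_{a_i}$ and $T_{\sigma,j}\subseteq Q_{a_i}$. This gives \ref{disjoint}.

To prove \ref{split}, let $|U|\geq h$. Choose $a_1,\ldots,a_{r-1}$ in turn, obtaining $a_j$ by applying \eqref{onesplit} to $U\cap Q_{a_1}\cap\cdots\cap Q_{a_{j-1}}$. This is possible because that set has size at least $|U|/(2k)^{j-1}\geq 2k$. Each set $U\cap T_{\sigma,j}$ then has size at least $|U|/h$.

Finally, suppose that $x_1,\ldots,x_4$ violate \ref{nocross}. One biclique has $\{x_1,x_4\}$ and $\{x_2,x_3\}$ on opposite sides, and one has $\{x_1,x_2\}$ and $\{x_3,x_4\}$ on opposite sides. These bicliques are different, since $x_1x_2$ is an edge of the first but not of the second. Both contain the edge $x_1x_3$, a contradiction.
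\end{proof}

\section{Blocks}
\label{blocks}

We now combine a splitter with the lines of $\F_q^4$. The resulting system of blocks takes the place of the graph of large girth in Theorem \ref{conditional}.

Let $q$ be a large power of 3, let $V=\F_q^4$ and let $N=q^4$. By Lemma \ref{splitterexists}, fix a splitter $(T_{\sigma,j})$ on $V$ of order
\begin{equation}
\label{hbound}
h\leq\exp\left((\log q)^{1/2+o(1)}\right).
\end{equation}
The splitter need have no relation to the linear structure of $V$. For $t\in\F_q^*=\F_q\setminus\{0\}$ put
$$u(t)=(t,t^2,t^3,t^4).$$
By the Vandermonde determinant, any four of these vectors are linearly independent. Choose pairwise disjoint sets $D_1,\ldots,D_h\subseteq\F_q^*$, each of size at least $q/(2h)$.

Let $M$ be a power of 3 with $3^r\leq M\leq q$, to be specified later. Let $L$ be an additive subgroup of $\F_q$ of index $M$, and put $s=|L|=q/M$. Choose $g_1,\ldots,g_r\in\F_q$ which are linearly independent over $\F_3$ modulo $L$. As $1\neq-1$ in $\F_3$,
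\begin{equation}
\label{sidon}
\text{the cosets $g_j-g_i+L$ are distinct for distinct ordered pairs $(i,j)$ with $i\neq j$.}
\end{equation}
Write $W_t=\{\lambda u(t):\lambda\in L\}$, which is a subgroup of $V$ of size $s$.

\begin{definition}
A \emph{block} is a pair $B=(t,X)$, where $t\in D_\sigma$ for some $\sigma\in[h]$ and $X$ is a coset of $W_t$ in $V$. Its \emph{direction} is $t$. For $j\in[r]$, its $j$th \emph{cell} is $X+g_ju(t)$, and its $j$th \emph{part} is
$$B_j=(X+g_ju(t))\cap T_{\sigma,j}.$$
Two points are \emph{linked} in $B$ if they lie in different parts of $B$.
\end{definition}

The first property of blocks is that a short cycle of linked points never leaves a block.

\begin{lemma}
\label{shortcycles}
Let $2\leq l\leq 4$ and let $x_1,\ldots,x_l\in V$ be distinct. Suppose that for each $m\in[l]$ the points $x_m$ and $x_{m+1}$ are linked in a block $B^m$, where $x_{l+1}=x_1$. Then $B^1=\cdots=B^l$.
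\end{lemma}

\begin{proof}
Let $t_m$ be the direction of $B^m$. Then $x_{m+1}-x_m=\lambda_mu(t_m)$ for some $\lambda_m\neq 0$, and $\sum_m\lambda_mu(t_m)=0$. By linear independence, the coefficients $\lambda_m$ belonging to any one direction sum to zero. In particular no direction occurs exactly once. So either all the directions are equal, or $l=4$ and two directions occur twice each.

Suppose first that all the directions equal $t\in D_\sigma$. A point $x$ lies in a part of at most one block $(t,X)$. Indeed, by \ref{disjoint} the number $j$ of the part is determined by the condition $x\in T_{\sigma,j}$, and then $X=x-g_ju(t)+W_t$. Applying this to $x_2,\ldots,x_l$ gives $B^1=\cdots=B^l$.

Suppose now that two directions occur twice each. If $t_m=t_{m+1}$ for some $m$, then $\lambda_m+\lambda_{m+1}=0$ and $x_m=x_{m+2}$, which is impossible. Hence $t_1=t_3$ and $t_2=t_4$, and the points form a parallelogram:
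$$x_2-x_1=x_3-x_4,\qquad x_4-x_1=x_3-x_2.$$
If $x$ and $y$ lie in the $i$th and $j$th parts of a block of direction $t$, where $i\neq j$, then $y-x=\lambda u(t)$ with $\lambda\in g_j-g_i+L$. By \eqref{sidon}, the vector $y-x$ and the direction $t$ determine the ordered pair $(i,j)$. So if $t_1\in D_\sigma$, the first equation shows that $x_1,x_4\in T_{\sigma,i}$ and $x_2,x_3\in T_{\sigma,j}$ for some $i\neq j$. Likewise, if $t_2\in D_{\sigma'}$, the second shows that $x_1,x_2\in T_{\sigma',i'}$ and $x_3,x_4\in T_{\sigma',j'}$ for some $i'\neq j'$. This contradicts \ref{nocross}.
\end{proof}

The second property is that every set of size slightly more than $q^3$ meets all the parts of many blocks. It follows from a variance estimate, which is a variant of the eigenvalue computation for Wenger graphs \cite{CLL}.

\begin{lemma}
\label{variance}
Let $A\subseteq V$ have size $\delta N$. Then
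$$\sum_{t\in\F_q^*}\E_X\left(\frac{|A\cap X|}{s}-\delta\right)^2\leq 4M\delta,$$
where in the term indexed by $t$ the set $X$ is a uniformly random coset of $W_t$.
\end{lemma}

\begin{proof}
Let $\psi$ be a non-trivial additive character of $\F_q$, and write the indicator function of $A$ as $\sum_{\xi\in V}c_\xi\psi(\xi\cdot x)$. Then $c_0=\delta$ and $\sum_\xi|c_\xi|^2=\delta$. The set
$$L^\perp=\{a\in\F_q:\psi(a\lambda)=1\text{ for all }\lambda\in L\}$$
has size $M$. Averaging over cosets of $W_t$ preserves the character $\psi(\xi\cdot x)$ if $\xi\cdot u(t)\in L^\perp$, and sends it to zero otherwise. By Parseval's identity, the sum in the lemma equals
$$\sum_{\xi\neq 0}|c_\xi|^2\,\bigl|\{t\in\F_q^*:\xi\cdot u(t)\in L^\perp\}\bigr|.$$
For $\xi\neq0$, the polynomial $\xi\cdot u(t)$ is non-constant and has degree at most four, so it takes each of the $M$ values in $L^\perp$ at most four times.
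\end{proof}

\begin{definition}
Let $U\subseteq V$ have size $\rho N$. A block $B$ is \emph{rich} for $U$ if $|U\cap B_j|\geq\rho s/(2h)$ for every $j\in[r]$.
\end{definition}

\begin{lemma}
\label{rich}
If $U\subseteq V$ and $|U|\geq 64rMh^2q^3$, then at least $NM/(4h)$ blocks are rich for $U$.
\end{lemma}

\begin{proof}
Write $|U|=\rho N$, so that $\rho q\geq 64rMh^2$. By \ref{split} there is a $\sigma$ such that each set $A_j=U\cap T_{\sigma,j}$ has size $\delta_jN$ with $\delta_j\geq\rho/h$. The number of blocks with direction in $D_\sigma$ is $|D_\sigma|N/s\geq NM/(2h)$. Let $B$ be one of them, chosen uniformly at random.

The direction $t$ of $B$ is uniform in $D_\sigma$. Given $t$, the $j$th cell of $B$ is a uniformly random coset of $W_t$, and its intersection with $A_j$ is $U\cap B_j$. By Lemma \ref{variance} and Chebyshev's inequality,
$$\Prob\left(|U\cap B_j|<\frac{\delta_js}{2}\right)\leq\frac{4}{\delta_j^2}\cdot\frac{4M\delta_j}{|D_\sigma|}\leq\frac{32Mh^2}{\rho q}\leq\frac1{2r}.$$
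Summing over $j\in[r]$ shows that $B$ is rich with probability at least $1/2$.
\end{proof}

\section{Proof of Theorem \ref{main}: the Lower Bound}

We use the blocks of Section \ref{blocks}, where $M$ is the least power of 3 which is at least $\max\{3^r,8h^2\log N\}$. Put $n_0=64rMh^2q^3$. By \eqref{hbound} we have $M\leq q$ for large $q$, and
\begin{equation}
\label{nzero}
n_0\leq q^3\exp\left((\log q)^{1/2+o(1)}\right).
\end{equation}

Define a random $r$-graph $H$ on $V$ as follows. Independently for each block $B$, choose a point $v_B$ uniformly from the first cell of $B$. If $v_B\in B_1$, then $B$ contributes to $H$ all the edges
$$\{v_B,x_2,\ldots,x_r\}\qquad\text{with }x_2\in B_2,\ \ldots,\ x_r\in B_r.$$
Otherwise $B$ contributes nothing.

Any two vertices of an edge are linked in the block which contributed it. By Lemma \ref{shortcycles}, all the edges of a Berge cycle of length at most four come from a single block $B$, so they all contain $v_B$. Thus $H$ has no non-trivial Berge cycle of length at most four. In particular it contains no $C_4^r$.

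Let $U\subseteq V$ have size $n_0=\rho N$. If $B$ is rich for $U$, then $U$ meets each of $B_2,\ldots,B_r$, so $U$ contains an edge as soon as $v_B\in U\cap B_1$. This has probability at least $\rho/(2h)$, independently for different blocks. By Lemma \ref{rich},
$$\Prob(U\text{ is independent})\leq\exp\left(-\frac{\rho}{2h}\cdot\frac{NM}{4h}\right)=\exp\left(-\frac{n_0M}{8h^2}\right)\leq N^{-n_0}.$$
There are fewer than $N^{n_0}$ choices of $U$, so some outcome satisfies $\alpha(H)<n_0$.

Finally fix $\eps\in(0,1/2)$ and let $n$ be large. Take $q$ to be the largest power of 3 with $q^3\leq n\exp(-(\log n)^{1/2+\eps})$. By \eqref{nzero} we have $n_0\leq n$, and therefore
$$R(C_4^r,K_n^r)>q^4\geq 3^{-4}n^{4/3}\exp\left(-\tfrac43(\log n)^{1/2+\eps}\right).$$
Since $\eps$ is arbitrary, the lower bound follows. \qed

\section{Proof of Theorem \ref{main}: the Upper Bound}

Let $H$ be a $C_4^r$-free $r$-graph on $N$ vertices, and put $p=2\alpha(H)/N$. We have to show that $p=\Omega(N^{-1/4})$, so we may assume that $p\leq 1/(16r^2)$. We shall weight the edges of $H$ and count paths of length two.

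Select each vertex independently with probability $p$, and let $\mathcal M$ be a maximal family of disjoint edges inside the selected set. The selected vertices not covered by $\mathcal M$ form an independent set, so $\E|\mathcal M|\geq(pN-\alpha(H))/r=pN/(2r)$. Give each edge $e$ the weight $w(e)=\Prob(e\in\mathcal M)/p$. A non-empty set $S$ lies in at most one member of $\mathcal M$, and does so only if all its vertices are selected. Hence
\begin{equation}
\label{weights}
\sum_e w(e)\geq\frac N{2r}\qquad\text{and}\qquad\sum_{e\supseteq S}w(e)\leq p^{|S|-1}\quad\text{for all }S\neq\emptyset.
\end{equation}

We use a version of the heavy pairs of \cite{KMV,Mer}. Call a set $S$ of at least two vertices \emph{flexible} if, for every set $Z$ of at most $4r$ vertices outside $S$, some edge of $H$ contains $S$ and misses $Z$. Every edge is flexible. If $S$ is not flexible, call a set $Z$ which shows this a \emph{barrier} for $S$. We record three facts.
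\begin{enumerate}[label=(F\arabic*)]
\item\label{nocycle} No four flexible sets form a $C_4$. Otherwise we could enlarge them one at a time to edges, each time avoiding the other vertices of the current cycle, and obtain a $C_4^r$.
\item\label{fewtriples} A non-flexible pair lies in at most $4r$ flexible triples, because the third vertex must belong to a given barrier for the pair.
\item\label{lighttriple} The edges containing a non-flexible triple have total weight at most $4rp^3$. This follows from \eqref{weights}, because they all meet a given barrier for the triple.
\end{enumerate}

To each edge $e$ we assign a flexible set $f(e)\subseteq e$, two distinct vertices $x(e),y(e)\in f(e)$, and one of four classes. If $e$ contains no flexible triple, then $r\geq4$, so by \ref{nocycle} it contains a non-flexible pair. Take $\{x(e),y(e)\}$ to be such a pair, let $f(e)=e$, and put $e$ in class~1. Otherwise let $f(e)$ be a flexible triple in $e$. We can name its vertices $x=x(e)$, $y=y(e)$ and $v=v(e)$ so that one of the following holds:
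\begin{itemize}
\item neither $xy$ nor $xv$ is flexible (class 2);
\item $xy$, $xv$ and $yv$ are all flexible (class 3);
\item $xv$ and $yv$ are flexible but $xy$ is not (class 4).
\end{itemize}
Fix a class $\mathcal E$ of total weight $W\geq N/(8r)$.

A \emph{cherry} is an ordered pair $(e,e')$ of edges of $\mathcal E$ with $y(e)=y(e')$ and $|e\cap e'|=1$. Its weight is $w(e)w(e')$ and its \emph{ends} are $(x(e),x(e'))$. By the Cauchy--Schwarz inequality, the ordered pairs with $y(e)=y(e')$ have total weight at least $W^2/N$. By \eqref{weights}, those which share a second vertex have total weight at most $rpW$. So the total weight of the cherries is at least
\begin{equation}
\label{cherries}
W\left(\frac WN-rp\right)\geq\frac{N}{128r^2}.
\end{equation}

\begin{claim}
\label{throughz}
For distinct vertices $x,x',z$, the cherries $(e,e')$ with ends $(x,x')$ and with $z\in f(e)$ have total weight at most $20r^2p^4$.
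\end{claim}

\begin{proof}
Let $a$ be the total weight of the edges $e$ which occur as the first edge of such a cherry. Let $b$ be the maximum, over all vertices $y$, of the total weight of the edges $e'\in\mathcal E$ with $x(e')=x'$ and $y(e')=y$. The weight in the claim is at most $ab$.

In class 1 we have $a\leq p$, because each $e$ contains $x$ and $z$. Each edge $e'$ counted by $b$ contains $x'$, $y$ and a vertex of a given barrier for $x'y$. These three vertices form a non-flexible triple, so $b\leq16r^2p^3$ by \ref{lighttriple}.

In the other classes $f(e)$ and $f(e')$ are triples, and the edges containing a given triple have weight at most $p^2$. In class 2 the pairs $xz$ and $x'y$ are not flexible, so $a,b\leq4rp^2$ by \ref{fewtriples}. In class 3 we have $a,b\leq p^2$, since by \ref{nocycle} a pair lies in at most one triangle of flexible pairs.

In class 4, \ref{fewtriples} shows that $b\leq4rp^2$, and that the edges with $y(e)=z$ contribute at most $4rp^2$ to $a$. It is enough to show that the cherries with $v(e)=z$ all have the same vertex $y(e)$, for then $a\leq(4r+1)p^2$. Suppose that two of them have
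$$f(e_i)=\{x,z,y_i\},\qquad f(e_i')=\{x',v_i,y_i\}\qquad(i=1,2)$$
with $y_1\neq y_2$. Neither $f(e_1')$ nor $f(e_2')$ contains $z$. Also $\{v_1,v_2\}$ is disjoint from $\{y_1,y_2\}$, since the pairs $x'v_i$ are flexible and the pairs $x'y_i$ are not. If $v_1=v_2$, then the flexible pairs $zy_1$, $y_1v_1$, $v_1y_2$, $y_2z$ form a $C_4$. If $v_1\neq v_2$, then the flexible sets $zy_1$, $f(e_1')$, $f(e_2')$, $y_2z$ form a $C_4$. Both contradict \ref{nocycle}.
\end{proof}

Now take a cherry $(e_0,e_0')$ with ends $(x,x')$, and let $Z=(f(e_0)\cup f(e_0'))\setminus\{x,x'\}$, so that $|Z|\leq 2r$. For every cherry $(e,e')$ with the same ends, one of $f(e)$ and $f(e')$ meets $Z$, as otherwise $f(e_0)$, $f(e_0')$, $f(e')$, $f(e)$ would form a $C_4$. By Claim \ref{throughz} and symmetry, the cherries with ends $(x,x')$ have total weight at most $2|Z|\cdot 20r^2p^4\leq80r^3p^4$. Summing over the ends and comparing with \eqref{cherries} gives
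$$\frac N{128r^2}\leq80r^3p^4N^2.$$
Thus $p=\Omega(N^{-1/4})$, that is, $\alpha(H)=\Omega(N^{3/4})$. This completes the proof of Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{girthfive}}

As in the conditional argument of \cite{NV}, we replace the random stars by random copies of a dense 3-graph of girth at least five. We use the blocks of Section \ref{blocks} with $r=3$ and $M=27$, so that $s=q/27$.

A random partition of the vertices of a 3-graph into three classes leaves, on average, a proportion $2/9$ of the edges with one vertex in each class. So by Proposition \ref{lv}, after adding isolated vertices, there is a 3-partite 3-graph $F$ of girth at least five with three classes of size $s$ and exactly $\lceil s^{3/2}/30\rceil$ edges. Two edges of $F$ share at most one vertex. Two vertices of $F$ are the ends of at most one path of two edges, so $F$ has at most $9s^2$ ordered pairs of distinct intersecting edges.

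For each block $B$, map the three classes of $F$ to the three cells of $B$ by uniformly random bijections, all choices being independent. Keep those image edges which lie in $B_1\cup B_2\cup B_3$, and let $H$ be the 3-graph on $V$ formed by all the edges kept. By Lemma \ref{shortcycles}, a Berge cycle of length at most four in $H$ would lie in a single copy of $F$. Hence $H$ has girth at least five.

Fix $\eps\in(0,1/4)$, and let $U\subseteq V$ have size $n_0=\lceil q^{13/4+\eps}\rceil=\rho N$. Let $B$ be rich for $U$, and fix a subset of size $a=\lceil\rho s/(2h)\rceil$ of each set $U\cap B_j$. The preimages of these subsets are independent uniformly random $a$-subsets of the classes of $F$. Let $Y$ be the number of edges of $F$ which they span, and put $\theta=a/s$. Since $h=q^{o(1)}$,
$$\theta=q^{-3/4+\eps+o(1)}\qquad\text{and}\qquad\mu:=\E Y=|E(F)|\theta^3=q^{-3/4+3\eps+o(1)}.$$
Considering separately equal, disjoint and distinct intersecting pairs of edges, we find that
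$$\E Y^2\leq\mu+\mu^2+9s^2\theta^5=(1+o(1))\mu.$$
Therefore $B$ contributes an edge inside $U$ with probability at least $\Prob(Y>0)\geq\mu^2/\E Y^2\geq\mu/2$.

Lemma \ref{rich} applies to $U$ when $q$ is large, and gives
$$\Prob(U\text{ is independent})\leq\exp\left(-\frac{\mu}{2}\cdot\frac{NM}{4h}\right)=\exp\left(-q^{13/4+3\eps+o(1)}\right)\leq N^{-n_0}.$$
So some outcome has $q^4$ vertices and no independent set of size $\lceil q^{13/4+\eps}\rceil$. Given $n$, take the largest power $q$ of 3 for which this size is at most $n$. As $\eps$ can be arbitrarily small, the theorem follows. \qed

\section{Further Remarks}

Our construction gives no new graphs of large girth. Lemma \ref{shortcycles} concerns only those cycles which enter and leave each block through different parts. These are the only cycles relevant to the hypergraph, and this is why the girth conjecture can be avoided.

The loss in the lower bound of Theorem \ref{main} is polynomial in $\log n$ and in the number $k$ of Lemma \ref{smallindependence}. A graph with a partition into $k$ bicliques has chromatic number at most $\exp(O((\log k)^2))$ (see \cite{MV}), so the exponent $1/2$ in that lemma cannot be lowered. We do not know whether $R(C_4^r,K_n^r)$ is within a power of $\log n$ of $n^{4/3}$.

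We have not proved the lower bound of Conjecture \ref{conj} for any $l\geq6$. The moment curve in $\F_q^l$ still forces every direction on a cycle of length at most $l$ to be repeated. However, a hexagon with steps $a,-b,c,-a,b,-c$ can alternate between two sets $T_{\sigma,i}$ and $T_{\sigma,j}$, and \ref{nocross} does not exclude it. The next case to decide is whether $R(C_6^3,K_n^3)\geq n^{6/5-o(1)}$.

\begin{thebibliography}{99}

\bibitem{AHHM} N. Alon, S. Hanneke, R. Holzman and S. Moran, A theory of PAC learnability of partial concept classes, \emph{Proc. 62nd IEEE Symposium on Foundations of Computer Science} (FOCS 2021).

\bibitem{BBGJK} K. Balodis, S. Ben-David, M. G\"o\"os, S. Jain and R. Kothari, Unambiguous DNFs and Alon--Saks--Seymour, \emph{Proc. 62nd IEEE Symposium on Foundations of Computer Science} (FOCS 2021).

\bibitem{BDM} A. Basu, A. Dhawan and A. Methuku, Ramsey numbers of loose triangles versus cliques, arXiv:2611.16957.

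\bibitem{Ben} C. T. Benson, Minimal regular graphs of girths eight and twelve, \emph{Canad. J. Math.} 18 (1966).

\bibitem{BK} T. Bohman and P. Keevash, The early evolution of the $H$-free process, \emph{Invent. Math.} 181 (2010).

\bibitem{CLRZ} Y. Caro, Y. Li, C. C. Rousseau and Y. Zhang, Asymptotic bounds for some bipartite graph: complete graph Ramsey numbers, \emph{Discrete Math.} 220 (2000).

\bibitem{CLL} S. M. Cioab\u{a}, F. Lazebnik and W. Li, On the spectrum of Wenger graphs, \emph{J. Combin. Theory Ser. B} 107 (2014).

\bibitem{CGJ} C. Collier-Cartaino, N. Graber and T. Jiang, Linear Tur\'an numbers of linear cycles and cycle-complete Ramsey numbers, \emph{Combin. Probab. Comput.} 27 (2018).

\bibitem{Goos} M. G\"o\"os, Lower bounds for clique vs.\ independent set, \emph{Proc. 56th IEEE Symposium on Foundations of Computer Science} (FOCS 2015).

\bibitem{HS} H. Huang and B. Sudakov, A counterexample to the Alon--Saks--Seymour conjecture and related problems, \emph{Combinatorica} 32 (2012).

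\bibitem{KMV} A. Kostochka, D. Mubayi and J. Verstra\"ete, Hypergraph Ramsey numbers: triangles versus cliques, \emph{J. Combin. Theory Ser. A} 120 (2013).

\bibitem{LV} F. Lazebnik and J. Verstra\"ete, On hypergraphs of girth five, \emph{Electron. J. Combin.} 10 (2003).

\bibitem{Mer} A. M\'eroueh, The Ramsey number of loose cycles versus cliques, arXiv:1504.03668.

\bibitem{MV} D. Mubayi and S. Vishwanathan, Bipartite coverings and the chromatic number, \emph{Electron. J. Combin.} 16 (2009).

\bibitem{NV} J. Nie and J. Verstra\"ete, Ramsey numbers for non-trivial Berge cycles, arXiv:2102.03720.

\bibitem{Wen} R. Wenger, Extremal graphs with no $C^4$'s, $C^6$'s, or $C^{10}$'s, \emph{J. Combin. Theory Ser. B} 52 (1991).

\end{thebibliography}

\end{document}
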